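\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\bL}{\underline{L}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{{\bf Folded Generators for Polynomial Identity Testing:\\
Optimal Trade-offs at Every Level of Hardness}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
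We give a conversion of hard polynomials into hitting sets for arithmetic
circuits whose seed length is optimal at every level of hardness. From any
$k$-variate polynomial of degree $d$ that needs circuits of size $(skd)^{c}$
over $\CC$, where $c$ is an absolute constant, we obtain a generator with $2k$
seed variables that hits all circuits whose size, degree and number of variables
are at most $s$. The generator of Kabanets and Impagliazzo uses about
$k^2/\log s$ seed variables. A linear seed was known only for much harder
polynomials, of complexity $s^{\Omega(k)}$.

The generator outputs one symbol of a {\em folded} polynomial code, namely
$(P(x),P(ax),\dots,P(a^{n-1}x))$, where $x$ and $a$ are vectors multiplied
coordinatewise. Folded Reed-Solomon codes can be list decoded because one
algebraic relation among these entries nearly determines $P$. We prove that a
relation with a small circuit gives $P$ a small circuit.

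The resulting hitting sets have size $s^{O(k)}$, and we show that no black-box
construction achieves $s^{o(k)}$. In particular, black-box methods cannot derive
polynomial-size hitting sets from an exponentially hard multilinear polynomial.
We also treat circuits of unbounded degree, assuming hardness of approximation,
and polynomials of individual degree less than $p$ over finite fields of
characteristic $p$.
\end{abstract}

\newpage
\section{Introduction}

\subsection{Background on Algebraic Hardness versus Randomness}

An arithmetic circuit computes a polynomial from variables and constants using
additions and multiplications. We write $L(f)$ for the least number of gates
needed to compute $f$. Polynomial identity testing is the problem of deciding
whether a given circuit computes the zero polynomial. Evaluation at a random
point solves it, and removing this randomness is a central goal of algebraic
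complexity.

Let $\cC(s)$ be the class of polynomials $C$ in $s$ variables that have degree at
most $s$ and $L(C)\le s$. A {\em hitting set} for $\cC(s)$ is a set of points on
which no nonzero member of the class vanishes identically. Hitting sets of
polynomial size exist, but an explicit small one would yield an explicit hard
polynomial~\cite{HS80,Agr05}. One therefore assumes that a hard polynomial $P$ is
available, and asks how small a hitting set can be built from it.

The usual intermediate object is a {\em generator}. This is a polynomial map $G$
in $r$ variables such that $C\circ G\ne0$ for every nonzero $C\in\cC(s)$. If $G$
has degree $\poly(s)$, its values on a grid form a hitting set of size
$s^{O(r)}$. The number $r$ is the {\em seed length}, and it is the parameter to
minimize. When $P$ has $k$ variables, the natural target is $r=O(k)$, the number
of field elements needed to evaluate $P$ once.

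Kabanets and Impagliazzo~\cite{KI04} gave the first trade-off of this kind, by
adapting the Nisan-Wigderson generator~\cite{NW94}. From a multilinear $P$ with
$L(P)\ge s^{c}$ they obtain seed length $O(k^2/\log s)$, and hitting sets of size
$2^{O(k^2)}$. The seed is linear in $k$ only when $P$ is exponentially hard. The
loss comes from the combinatorial designs in the construction, and better designs
do not exist.

Boolean generators once suffered from the same loss. It was reduced by
Impagliazzo, Shaltiel and Wigderson~\cite{ISW06}, and then eliminated by Shaltiel
and Umans~\cite{SU05} and Umans~\cite{Uma03}. Their proofs recover the {\em
values} of the hard function, by a procedure that branches on the bits of its
input. This does not give an arithmetic circuit for a formal polynomial, so these
results do not apply under algebraic hardness assumptions.

Guo, Kumar, Saptharishi and Solomon~\cite{GKSS22} found an algebraic generator
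with seed length $2k$ that avoids designs. In characteristic zero, it hits
$n$-variate circuits of size $s$ and degree $D$ provided
\[ L(P) > n^{O(k)}\cdot\poly(s,D,d), \]
where $d$ is the degree of $P$. For constant $k$ this gives polynomial-size
hitting sets, improving on the bootstrapping results of~\cite{AGS19,KST23}.
Because of the factor $n^{O(k)}$, however, the condition can hold only when $d$
is polynomially large in $n$. It never holds for a multilinear polynomial such as
the permanent. Whether a linear seed suffices for {\em every} hard polynomial
has, to the best of our knowledge, remained open since~\cite{KI04}.

\subsection{Our Results}

We show that a linear seed always suffices over $\CC$. Our main result
(Theorem~\ref{thm:main}) is a generator with seed length $2k$ that works as soon
as
\[ L(P) \ge c\cdot sD\,n^2k^2d^4\log(k+d) \]
for an absolute constant $c$. It follows that a $k$-variate polynomial with
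individual degrees less than $\Delta$ and complexity above $s^{15}$ gives a
hitting set for $\cC(s)$ of size $(s\Delta)^{O(k)}$, provided $k\log\Delta\le s$
(Theorem~\ref{thm:hitting}). Table~\ref{tab:compare} lists some consequences.

\begin{table}[h]
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|}
\hline
Hard polynomial & Size from \cite{KI04} & This paper\\ \hline
multilinear, $k$ variables, complexity $s^{c}$ & $2^{O(k^2)}$ & $2^{O(k\log s)}$\\
multilinear family of complexity $2^{k^{\eps}}$ & $2^{O(\log^{2/\eps}s)}$ &
  $2^{O(\log^{1+1/\eps}s)}$\\
$m\times m$ permanent, if its complexity is $2^{\Omega(m)}$ & $2^{O(\log^4 s)}$ &
  $2^{O(\log^3 s)}$\\
univariate, degree $\Delta$, complexity $s^{c}$ & $2^{O(\log^2\Delta)}$ &
  $\Delta^{O(1)}$\\ \hline
\end{tabular}
\end{center}
\caption{Sizes of hitting sets for $\cC(s)$ over $\CC$. The bound in the last row
was known for $\Delta=s^{O(1)}$~\cite{GKSS22}.}
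\label{tab:compare}
\end{table}

The trade-off is optimal in two senses. First, it matches the classical
conversion in the opposite direction. Passing from a hitting set to a hard
polynomial and back now changes both $s$ and the size of the set only
polynomially (Remark~\ref{rem:converse}). Second, we prove that every black-box
construction needs hitting sets of size $s^{\Omega(k)}$
(Theorem~\ref{thm:lower}). For exponentially hard multilinear polynomials this
shows that the quasi-polynomial bound of~\cite{KI04} cannot be improved by such
methods. In the Boolean world, by contrast, exponential hardness gives
polynomial-time derandomization~\cite{IW97}.

We give two extensions. If $P$ is hard even to approximate, the same generator
hits small circuits of arbitrary degree (Theorem~\ref{thm:border}). Over a finite
field of characteristic $p$, it hits all polynomials with small circuits and
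individual degrees less than $p$, assuming hardness over that field only
(Theorem~\ref{thm:finite}). We do not handle larger individual degrees in
characteristic $p$. Section~\ref{sec:concl} explains the obstacle.

\subsection{Bibliographic Remarks}

Our starting point is the folded Reed-Solomon code of Guruswami and
Rudra~\cite{GR08}, which builds on the work of Parvaresh and Vardy~\cite{PV05}.
A symbol of that code is a window $(f(x),f(\gamma x),\dots,f(\gamma^{n-1}x))$.
The decoder finds a relation $Q(X,f(X),f(\gamma X),\dots)=0$ and then shows that
it has few solutions $f$. We study the same kind of equation for multivariate
polynomials, and bound the circuit complexity of its solutions. The generator
of~\cite{GKSS22} is related in a similar way to Kopparty's decoder for
multiplicity codes~\cite{Kop15}. Folding has also been used for unconditional
identity tests of restricted models, notably by Forbes and Shpilka~\cite{FS13}.

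The idea of moving a predictor along a window is due to Ta-Shma, Zuckerman and
Safra~\cite{TZS06}. Shaltiel and Umans~\cite{SU05} introduced windows along the
orbit of a linear map of large order, and the use of several strides to reach
distant points of the orbit quickly. Lemma~\ref{lem:jump} is their idea, and the
cyclic group in Section~\ref{sec:finite} is the one they use. Our theorem can be
regarded as the algebraic counterpart of theirs.

The hybrid argument in Lemma~\ref{lem:slide} is the one from~\cite{NW94,KI04}.
Computing roots by Newton iteration on homogeneous parts is standard; see
\cite{Kal89,DSY09,GKSS22}. The perturbation in Section~\ref{sec:border} is
B\"urgisser's~\cite{Bur04}.

The new step is the passage from points of an orbit to a {\em symbolic} point
(Lemma~\ref{lem:subst}). We use a cyclic group that contains many points on each
of $k$ independent lines. Interpolation along these lines then introduces the
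variables one at a time, while only a single window is kept. The black-box lower
bound also appears to be new.

\subsection{Organization}

Section~\ref{sec:folded} defines the generator and compares it with earlier ones.
Section~\ref{sec:slide} develops the basic reconstruction step and applies it to
foldings along the coordinate axes, which already suffices for constant $k$.
Section~\ref{sec:optimal} removes the exponential dependence on $k$ and proves
the main result. Section~\ref{sec:ext} contains the two extensions and the lower
bound, and Section~\ref{sec:concl} lists open questions.

\section{Folded Generators}
\label{sec:folded}

\subsection{Description of the Generator}

Circuits have addition and multiplication gates of fan-in two. Their inputs are
variables and arbitrary constants from a field $\K$, and we write $L_\K$ when the
field matters. Vectors are multiplied coordinatewise, so that
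$a^jx=(a_1^jx_1,\dots,a_k^jx_k)$, and $\one$ is the all-ones vector. Logarithms
are to base two. The parameters $k,d,s,D$ are positive integers, and $n\ge2$.

\begin{definition}[Folded generator]
Let $P\in\K[x_1,\dots,x_k]$ have degree at most $d$. The $n$-folded generator of
$P$ is the polynomial map
\[ G(x,a)=\bigl(P(x),\,P(ax),\,P(a^2x),\,\dots,\,P(a^{n-1}x)\bigr) \]
in the $2k$ variables $x,a$. For a fixed $a\in(\K^*)^k$ we write $G_a(x)$ for
$G(x,a)$, and call it the {\em window} at $x$ with {\em stride} $a$.
\end{definition}

The map $G$ has degree at most $nd$. When $k=1$ and $a$ generates the
multiplicative group of a finite field, $G_a(x)$ is a symbol of the folded
Reed-Solomon encoding of $P$.

We prove that $G$ is a generator by {\em reconstruction}: from a nonzero $C$ with
$C\circ G=0$ we build a small circuit for $P$. Such a $C$ satisfies
$C\circ G_a=0$ for every stride $a$, so the proof is free to choose strides.

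\subsection{Why might folding help?}

A relation $C\circ G_a=0$ allows one entry of the window to be computed from the
entries before it. For a general polynomial map this is of little use, since the
earlier entries are as hard to compute as the predicted one.

For a folded map, the window at $ax$ consists of the last $n-1$ entries of the
window at $x$ and one new entry. The same relation therefore predicts that entry,
and then the one after it. Each prediction takes as inputs values that the
circuit has already computed, so the costs of successive predictions {\em add}.
One window thus gives access to a long stretch of the orbit $x,ax,a^2x,\dots$.

An orbit is only a sequence of points, whereas we need $P$ at a symbolic point.
Interpolation closes this gap. Once we know $P$ at $d+1$ points of a line, we
know it at a symbolic point of that line.

\subsection{Relation to earlier generators}

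The Kabanets-Impagliazzo generator evaluates $P$ on $n$ subsets of the seed
variables. These subsets have small intersections, so that after most variables
are fixed, the inputs of the predictor can be written out monomial by monomial.
The small intersections are what force a long seed. In the folded generator all
entries depend on the same variables, and none of the nonconstant ones is written
out.

The generator of~\cite{GKSS22} outputs the first terms of the Taylor expansion of
$P$. Its reconstruction stores all derivatives of order up to $n$, and there are
$n^{\Theta(k)}$ of these. A similar cost appears in Section~\ref{sec:axes}, where
we store a $k$-dimensional box of values. In Section~\ref{sec:optimal} a single
window replaces the box.

\section{Reconstruction by sliding the window}
\label{sec:slide}

In this section and the next, $C\in\K[Y_1,\dots,Y_n]$ satisfies the following
assumption.
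\begin{quote}
$(\ast)$ \quad $C$ is nonzero, $L(C)\le s$, and $C$ has degree at most $D$ in
each variable. The characteristic of $\K$ is zero or larger than $D$.
\end{quote}
In particular $|\K|>D$.

\subsection{Facts about truncated power series}

The circuit that we build has inputs $u=(u_1,\dots,u_k)$. Let $\cR$ be the ring
of expressions
\[ v=v_0+v_1t+\dots+v_dt^d \pmod{t^{d+1}},\qquad
   v_0\in\K,\quad v_1,\dots,v_d\in\K[u]. \]
We write $\bar v$ for the scalar $v_0$, and use the same notation for vectors. An
element $v$ is {\em stored} if each of its coefficients is a constant, an input,
or the value of a gate already built. Adding or multiplying two stored elements
costs $O(d^2)$ new gates. We write $\partial_n$ for the partial derivative in
$Y_n$.

\begin{lemma}[Lifting a simple root]
\label{lem:newton}
Let $Q\in\K[Y_1,\dots,Y_n]$ and $v\in\cR^n$ satisfy $Q(v)=0$ and
$\partial_nQ(\bar v)\ne0$. If the first $n-1$ entries of $v$ are stored, then the
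last one can be stored using $O(d^3(L(Q)+1))$ new gates.
\end{lemma}
\begin{proof}
Write $v=(v',\phi)$ and $\kappa=\partial_nQ(\bar v)$. Define
\[ \phi_0=\bar\phi,\qquad \phi_{m+1}=\phi_m-\kappa^{-1}Q(v',\phi_m). \]
Suppose that $\delta=\phi_m-\phi$ vanishes modulo $t^{m+1}$, as it does for
$m=0$. Taylor expansion in the last variable gives
\[ Q(v',\phi_m)\equiv\partial_nQ(v)\,\delta\equiv\kappa\delta\pmod{t^{m+2}}, \]
so $\phi_{m+1}\equiv\phi\pmod{t^{m+2}}$. Hence $\phi_d=\phi$. Each of the $d$
iterations takes $L(Q)+2$ operations in $\cR$.
\end{proof}

\begin{lemma}[Interpolation]
\label{lem:interp}
Let $f\in\cR[\lambda]$ have degree at most $d$, and let
$\lambda_0,\dots,\lambda_d\in\K$ be distinct. If $f(\lambda_0),\dots,f(\lambda_d)$
and $y\in\cR$ are stored, then $f(y)$ can be stored using $O(d^4)$ new gates.
\end{lemma}
\begin{proof}
Lagrange's formula divides only by nonzero scalars, and takes $O(d^2)$ operations
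in $\cR$.
\end{proof}

\subsection{Using an annihilator as a predictor}

The next lemma is the only place where the circuit for $C$ is used.

\begin{lemma}[Sliding]
\label{lem:slide}
Assume $(\ast)$, and let $a\in(\K^*)^k$ satisfy $C\circ G_a=0$. There is a
nonzero polynomial $\sigma_a\in\K[x]$ of degree at most $nDd$ with the following
property. If $w\in\cR^k$ has $\sigma_a(\bar w)\ne0$, and
$P(w),P(aw),\dots,P(a^{n-2}w)$ are stored, then $P(a^{n-1}w)$ can be stored using
$O(sDd^3)$ new gates.
\end{lemma}
\begin{proof}
Substitute $P(x),P(ax),\dots$ for $Y_1,Y_2,\dots$ in $C$, one variable at a time.
We start from a nonzero polynomial and end with zero. Let $j$ be the first step
at which the result is zero. Just before this step we have a nonzero polynomial
in $x,Y_j,\dots,Y_n$ of degree at most $D$ in each $Y_i$. Since $|\K|>D$, it stays
nonzero when $Y_{j+1},\dots,Y_n$ are set to suitable constants.

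Set these variables to the same constants in $C$, and rename $Y_1,\dots,Y_j$ as
$Y_{n-j+1},\dots,Y_n$. Call the result $F$. After the invertible substitution
$x\mapsto a^{n-j}x$, we see that
\[ R(x,Y)=F\bigl(P(x),\dots,P(a^{n-2}x),Y\bigr) \]
is nonzero and has the root $Y=g(x)$, where $g(x)=P(a^{n-1}x)$. Thus
\begin{equation}
\label{eq:root}
R(x,Y)=(Y-g(x))^r\,U(x,Y),\qquad \sigma_a(x):=U(x,g(x))\ne0,
\end{equation}
for a polynomial $U$ and an integer $r$ with $1\le r\le D$.

Let $F_i$ be the coefficient of $c^i$ in $F(Y_1,\dots,Y_{n-1},Y_n+c)$. By
(\ref{eq:root}) we have $F_{r-1}\circ G_a=0$ and $F_r\circ G_a=\sigma_a$. The
second identity gives the bound on the degree of $\sigma_a$. Put $Q=F_{r-1}$.
Since $\partial_nQ=rF_r$,
\[ Q\circ G_a=0,\qquad (\partial_nQ)\circ G_a=r\sigma_a, \]
and $r$ is nonzero in $\K$ by $(\ast)$. Interpolation in $c$ expresses $Q$ as a
linear combination of $D+1$ shifts of $F$, so $L(Q)=O(sD)$. Now apply
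Lemma~\ref{lem:newton} with $v=G_a(w)$.
\end{proof}

We call one use of this lemma a {\em slide at $w$}. If the window $G_a(w)$ is
stored, then slides at $aw,a^2w,\dots,a^mw$ store $P(a^jw)$ for all $j<n+m$.

\subsection{Folding along the axes}
\label{sec:axes}

As a first application, we use strides that move one coordinate each. The result
is not needed later, but it shows the argument in its simplest form.

\begin{theorem}
\label{thm:axes}
Assume $(\ast)$, with $\K$ infinite. Let $b\in\K^*$ have multiplicative order
greater than $d$, and let $a_{(i)}$ be the vector with $b$ in coordinate $i$ and
$1$ elsewhere. If $C\circ G_{a_{(i)}}=0$ for $i=1,\dots,k$, then
$L(P)=O(sD\,n^{k-1}d^4)$.
\end{theorem}
\begin{proof}
For $z\in(\K^*)^k$ and $0\le i\le k$, put
$w_i=z\cdot(1+tu_1,\dots,1+tu_i,1,\dots,1)$, so that $\bar w_i=z$. Let $B_i$ be
the set of products $a_{(i+1)}^{j_{i+1}}\cdots a_{(k)}^{j_k}$ with exponents in
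$\{0,\dots,n-1\}$. We show by induction on $i$ how to store $P(gw_i)$ for all
$g\in B_i$. For $i=0$ these values are constants.

Let $i\ge1$ and $g\in B_i$. The window at $gw_{i-1}$ with stride $a_{(i)}$ is
stored. At most $d$ slides give $P(a_{(i)}^jgw_{i-1})$ for $0\le j\le d$. Consider
the value of $P$ at the point obtained by multiplying coordinate $i$ of
$gw_{i-1}$ by $\lambda$. It is a polynomial in $\lambda$ of degree at most $d$,
and we have stored its values at $1,b,\dots,b^d$. Lemma~\ref{lem:interp} gives its
value at $1+tu_i$, which is $P(gw_i)$.

The slides require finitely many nonzero polynomials to be nonzero at $z$, and we
choose $z$ accordingly. Each pair $(i,g)$ costs $O(sDd^4)$ gates, and there are
at most $2n^{k-1}$ pairs. At the end we have stored $P(z(\one+tu))$. This has
degree at most $d$ in $t$, so truncation loses nothing, and the sum of its
coefficients is $P(z(\one+u))$. Substituting $u_i=x_i/z_i-1$ gives $P(x)$.
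\end{proof}

For constant $k$ this recovers the trade-off of~\cite{GKSS22}. The factor
$n^{k-1}$ arises because a window in one direction gives no way to start sliding
in another.

\section{Generators with optimal seed length}
\label{sec:optimal}

We now use strides that are all powers of one element $\gamma\in(\K^*)^k$ of
finite order $M$. Let $\Gamma$ be the group generated by $\gamma$, and let
$\ell\ge1$ satisfy $M\le2^\ell$. In addition to $(\ast)$, suppose that
\begin{equation}
\label{eq:strides}
C\circ G_{\gamma^{2^i}}=0\quad\text{for }0\le i<\ell,
\qquad\text{and}\qquad |\K|>1+\ell MnDd .
\end{equation}
The product of $x_1\cdots x_k$ and all the polynomials
$\sigma_{\gamma^{2^i}}(gx)$, for $i<\ell$ and $g\in\Gamma$, is nonzero. Its degree
in each variable is less than $|\K|$. Fix a point $z\in\K^k$ at which it does not
vanish. Then $z\in(\K^*)^k$, and we may slide with any of the $\ell$ strides at
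any point whose constant term lies in $\Gamma z$.

Although $\Gamma$ will be exponentially large, each of its elements can be
reached with few slides.

\begin{lemma}[Jumping]
\label{lem:jump}
Let $w\in\cR^k$ have $\bar w=z$, and suppose that $G_\gamma(w)$ is stored. For
every $g\in\Gamma$, the value $P(gw)$ can be stored using $\ell n$ slides.
\end{lemma}
\begin{proof}
Write $g=\gamma^N$, where $N=\sum_{i<\ell}N_i2^i$ with $N_i\in\{0,1\}$. Put
$g_i=\gamma^{2^i}$, $w_0=w$ and $w_{i+1}=g_i^{N_i}w_i$. The window $G_{g_0}(w_0)$
is stored.

Suppose that $G_{g_i}(w_i)$ is stored, where $i<\ell$. With $n$ slides we store
$P(g_i^jw_i)$ for all $j<2n$. The $n$ values with $j\equiv N_i\pmod2$ form the
window $G_{g_{i+1}}(w_{i+1})$. After $\ell$ rounds, the first entry of the window
is $P(w_\ell)=P(gw)$.
\end{proof}

To interpolate, we need $\Gamma$ to contain many collinear points.

\begin{definition}[Rich elements]
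The element $\gamma$ is {\em $d$-rich} if $\K^k$ has a basis
$\beta_1,\dots,\beta_k$ such that, for each $i$, there are at least $d+1$ scalars
$\lambda\in\K$ with $\one+\lambda\beta_i\in\Gamma$.
\end{definition}

The next lemma is the central step. It turns one window into one window with the
{\em same} stride, and so it can be repeated without any branching.

\begin{lemma}[Symbolic substitution]
\label{lem:subst}
Let $\gamma$ be $d$-rich. Let $w\in\cR^k$ and $y\in\cR$ have $\bar w=z$ and
$\bar y=0$, and let $w'=(\one+y\beta_i)w$. If $G_\gamma(w)$ and $y$ are stored,
then $G_\gamma(w')$ can be stored using $O(sDn^2\ell d^4)$ new gates. Moreover
$\bar w'=z$.
\end{lemma}
\begin{proof}
For $0\le j<n$, define
\[ f_j(\lambda)=P\bigl(\gamma^j(\one+\lambda\beta_i)w\bigr)\in\cR[\lambda]. \]
This polynomial has degree at most $d$, and $f_j(y)$ is entry $j$ of
$G_\gamma(w')$. By richness, there are $d+1$ scalars $\lambda$ for which
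$\gamma^j(\one+\lambda\beta_i)$ lies in $\Gamma$. For each of them,
Lemma~\ref{lem:jump} stores $f_j(\lambda)$. Lemma~\ref{lem:interp} then stores
$f_j(y)$. In all we use $n(d+1)\cdot\ell n$ slides and $n$ interpolations. The
last assertion holds because $\bar y=0$.
\end{proof}

\begin{theorem}
\label{thm:recon}
Assume $(\ast)$ and $(\ref{eq:strides})$, and let $\gamma$ be $d$-rich. Then
\[ L_\K(P)=O\bigl(sDn^2k\ell d^4+k^2d^3\bigr). \]
\end{theorem}
\begin{proof}
We first store $y_1,\dots,y_k\in\cR$, with constant terms zero, such that
\[ E(y):=\prod_{i=1}^k(\one+y_i\beta_i)-(\one+tu)=0 . \]
Let $B$ be the invertible matrix with columns $\beta_1,\dots,\beta_k$. Start from
$y=0$, where $E(y)\equiv0\pmod t$. Suppose that $\bar y=0$ and
$E(y)\equiv0\pmod{t^m}$ for some $m\ge1$, and put $\delta=B^{-1}E(y)$. The
Jacobian of $E$ at $y$ is congruent to $B$ modulo $t$, so
\[ E(y-\delta)\equiv E(y)-B\delta=0\pmod{t^{m+1}}. \]
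After $d$ such updates we have $E(y)=0$. Each update takes $O(k^2)$ operations in
$\cR$, for a total of $O(k^2d^3)$ gates.

The window $G_\gamma(z)$ consists of constants, so it is stored. Apply
Lemma~\ref{lem:subst} with $y_i$ and $\beta_i$, for $i=1,\dots,k$ in turn. This
stores the window at
\[ z\prod_{i=1}^k(\one+y_i\beta_i)=z(\one+tu). \]
Its first entry is $P(z(\one+tu))$, which has degree at most $d$ in $t$. Adding
the coefficients and substituting $u_i=x_i/z_i-1$ gives a circuit for $P(x)$.
\end{proof}

It remains to find a rich element whose order is not too large. Roots of unity of
coprime orders provide one.

\begin{theorem}[Generators with linear seed length]
\label{thm:main}
Let $\K$ be algebraically closed, let $P\in\K[x_1,\dots,x_k]$ have degree at most
$d$, and let $G$ be its $n$-folded generator. If $C$ satisfies $(\ast)$ and
$C\circ G=0$, then
\[ L_\K(P)=O\bigl(sD\,n^2k^2d^4\log(k+d)\bigr). \]
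\end{theorem}
\begin{proof}
Among the first $k+d+1$ primes we can find $k$ primes $p_1,\dots,p_k$ that exceed
$d$ and differ from the characteristic. Each is $O((k+d)^2)$. Let $\zeta_i\in\K$
have order $p_i$, and put $\gamma=(\zeta_1,\dots,\zeta_k)$. Its order is
$M=p_1\cdots p_k$, so we may take $\ell=O(k\log(k+d))$.

By the Chinese remainder theorem, $\Gamma$ consists of all vectors whose $i$th
coordinate is a $p_i$th root of unity for every $i$. Let $\beta_i$ be the $i$th
standard basis vector. Then $\one+(\zeta-1)\beta_i\in\Gamma$ for each of the
$p_i\ge d+1$ powers $\zeta$ of $\zeta_i$. Hence $\gamma$ is $d$-rich. Condition
(\ref{eq:strides}) holds because $C\circ G=0$ and $\K$ is infinite, and
Theorem~\ref{thm:recon} applies.
\end{proof}

The roots of unity occur only in the proof. The generator itself is defined over
the ring that contains the coefficients of $P$. We now turn it into a hitting
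set, after splitting variables to keep the degree small.

\begin{theorem}[Hitting sets from hard polynomials]
\label{thm:hitting}
Let $s$ be sufficiently large. Let $P\in\Z[x_1,\dots,x_k]$ have individual degrees
less than $\Delta$, where $\Delta\ge2$ and $k\log\Delta\le s$. If
$L_\CC(P)>s^{15}$, then $\cC(s)$ over $\CC$ has a hitting set of
$(s\Delta)^{O(k)}$ integer points. If the coefficients of $P$ are given as a list
of $b$-bit integers, the set can be computed in time
$(s\Delta)^{O(k)}\poly(b)$.
\end{theorem}
\begin{proof}
Let $r=\lceil\log\Delta/\log s\rceil$. Writing exponents in base $s$, we obtain a
polynomial $\tilde P$ in variables $x_{i,j}$, for $1\le i\le k$ and $0\le j<r$,
that has individual degrees less than $s$ and becomes $P$ under the substitution
$x_{i,j}=x_i^{s^j}$. It has $kr\le2s$ variables and degree at most $d=2s^2$, and
$L(P)\le L(\tilde P)+O(s\log s)$.

Let $G$ be the $s$-folded generator of $\tilde P$, and let $\cH$ be the image of
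the grid $\{0,1,\dots,2s^4\}^{2kr}$ under $G$. Since $s^r\le s\Delta$, the size of
$\cH$ and the time to compute it are as claimed.

Suppose that a nonzero $C\in\cC(s)$ vanishes on $\cH$. The polynomial $C\circ G$
has degree at most $2s^4$ and vanishes on the grid, so it is zero.
Theorem~\ref{thm:main}, with $n=D=s$, gives $L(\tilde P)=O(s^{14}\log s)$. For
large $s$ this contradicts $L(P)>s^{15}$.
\end{proof}

The entries of Table~\ref{tab:compare} follow. In the second row take
$k=O(\log^{1/\eps}s)$, and in the third take $m=O(\log s)$. In the last row $k=1$,
and the hardness assumption forces $\Delta\ge s$.

\begin{remark}[The converse]
\label{rem:converse}
Suppose that $\cC(s)$ has a hitting set of size $h\le2^{s^{1/16}}$. Put
$\Delta=\lfloor\sqrt s\rfloor$, and let $k$ be least with $\Delta^k>h$. Solving a
linear system gives a nonzero $P$ in the first $k$ variables, with individual
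degrees less than $\Delta$, that vanishes on the set. For large $s$ its degree is
at most $s$, so $L(P)>s$. This is the argument of~\cite{HS80,Agr05}. Applying
Theorem~\ref{thm:hitting} to $P$ returns a hitting set for
$\cC(\lfloor s^{1/15}\rfloor)$ of size $(hs)^{O(1)}$. So the two conversions are
inverse to each other up to polynomial factors, throughout this range of $h$.
\end{remark}

\begin{remark}[The reconstruction is black-box]
\label{rem:blackbox}
The proof uses the circuit for $C$ only to evaluate $C$ at stored elements of
$\cR$. If $C$ has total degree at most $s$, such a value can be obtained from
$sd+1$ evaluations of $C$ at scalar values of $t$, followed by interpolation.
Hence, for {\em every} nonzero $C$ of degree at most $s$ that vanishes on the set
$\cH$ above, $P$ has a circuit with $s^{O(1)}$ gates, some of which apply $C$.
\end{remark}

\section{Extensions and a Matching Lower Bound}
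\label{sec:ext}

\subsection{Circuits of unbounded degree}
\label{sec:border}

A circuit of size $s$ can have degree $2^s$, and then the factor $D$ in
Theorem~\ref{thm:main} is too large. It disappears if we assume that $P$ is hard
to approximate. For a tuple $\mathbf f$ of polynomials, the {\em border
complexity} $\bL(\mathbf f)$ is the least $S$ such that $\mathbf f$ lies in the
Zariski closure of the set of tuples computed by circuits with at most $S$ gates.

\begin{theorem}
\label{thm:border}
Let $\K$ be algebraically closed of characteristic zero. Let $P$ and $G$ be as in
Theorem~\ref{thm:main}. If $C$ is a nonzero polynomial of any degree with
$\bL(C)\le s$ and $C\circ G=0$, then
\[ \bL(P)=O\bigl(s\,n^2k^2d^4\log(k+d)\bigr). \]
\end{theorem}
\begin{proof}
We repeat the proof of Theorem~\ref{thm:main}, now keeping track of the border
complexity of the tuple $\mathbf f$ of all coefficients stored so far. Adding an
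ordinary gate is a polynomial map on tuples, and so it increases $\bL(\mathbf f)$
by at most one. As $\K$ is infinite, the choice of $z$ needs no degree bound. It
suffices to show that a slide increases $\bL(\mathbf f)$ by $O(sd^3)$.

Obtain $F,R,U,g,r$ and $\sigma_a$ as in (\ref{eq:root}). Since $F$ is a
restriction of $C$, we have $\bL(F)\le s$. Consider a slide at $w$, so that
$\sigma_a(\bar w)\ne0$. Let $v'=(P(w),\dots,P(a^{n-2}w))$ and $\bar g=g(\bar w)$.
For $\eps\in\K$, define
\[ Q_\eps(Y_1,\dots,Y_n)=F(Y_1,\dots,Y_{n-1},Y_n+\eps)-R(\bar w,\bar g+\eps). \]
We look for a root of $Q_\eps(v',\cdot)$ of the form $g(w)+\eps\psi$, where
$\psi\in\cR$ has constant term zero. By (\ref{eq:root}), it is enough that
\begin{equation}
\label{eq:psi}
(1+\psi)^r\,U\bigl(w,\,g(w)+\eps(1+\psi)\bigr)=U(\bar w,\bar g+\eps).
\end{equation}
Modulo $t$, this equation holds at $\psi=0$. The derivative of its left side in
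$\psi$ at that point is
\[ \kappa(\eps)=r\,U(\bar w,\bar g+\eps)
   +\eps\,(\partial_YU)(\bar w,\bar g+\eps), \]
and $\kappa(0)=r\sigma_a(\bar w)\ne0$. The iteration of Lemma~\ref{lem:newton},
applied to (\ref{eq:psi}), gains one power of $t$ in each round and divides only
by $\kappa(\eps)$. It produces a solution $\psi(\eps)$ whose coefficients are
rational functions of $\eps$ with no pole at zero. Thus
$\phi(\eps)=g(w)+\eps\psi(\eps)$ is regular at zero, and $\phi(0)=g(w)$.

Fix $\eps\ne0$ with $\kappa(\eps)\ne0$. Then $Q_\eps(v',\phi(\eps))=0$, and
$\partial_nQ_\eps(\bar v',\bar g)=\eps^{r-1}\kappa(\eps)\ne0$. So the iteration of
Lemma~\ref{lem:newton} for $Q_\eps$ computes $\phi(\eps)$ from $v'$. With its
scalar constants held fixed, this iteration is a polynomial map of the pair
$(\mathbf f,F)$. It sends a tuple of complexity at most $S$ and a polynomial of
complexity at most $s$ to a tuple of complexity at most $S+O(sd^3)$. Taking
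closures,
\[ \bL\bigl(\mathbf f,\phi(\eps)\bigr)\le\bL(\mathbf f)+O(sd^3). \]
This is a closed condition that holds for all but finitely many $\eps$. It
therefore holds at $\eps=0$, where $\phi(0)=P(a^{n-1}w)$.
\end{proof}

\subsection{Finite fields}
\label{sec:finite}

The roots of unity in Theorem~\ref{thm:main} may generate an extension of
exponential degree. Over a finite field, the Frobenius map supplies a rich
element in a small extension. Hardness over the base field is then enough.

\begin{theorem}
\label{thm:finite}
Let $\F$ be a finite field of characteristic $p$. Let $P\in\F[x_1,\dots,x_k]$ have
degree at most $d$, and let $G$ be its $n$-folded generator. Let
$C\in\F[Y_1,\dots,Y_n]$ be nonzero, with $L_\F(C)\le s$ and individual degrees at
most $D<p$. If $C\circ G=0$ as a polynomial, then
\[ L_\F(P)\le s\cdot\poly(D,n,k,d,\log p). \]
\end{theorem}
\begin{proof}
Let $q$ be the least power of $p$ larger than $d+1$. Put $M=q^k-1$ and
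$\ell=\lceil k\log q\rceil$. Choose an extension $\K$ of $\F$ that contains
$\F_{q^k}$ and has more than $1+\ell MnDd$ elements. Its degree $e$ over $\F$ can
be taken polynomial in $k$ and $\log(qnDd)$.

The map $\iota:\F_{q^k}\to\K^k$ given by
$\iota(c)=(c,c^q,\dots,c^{q^{k-1}})$ is both multiplicative and $\F_q$-linear. Let
$\gamma$ be the image of a primitive element. Then
$\Gamma=\iota(\F_{q^k}^*)$ has order $M$. Let $b_1,\dots,b_k$ be a basis of
$\F_{q^k}$ over $\F_q$, and put $\beta_i=\iota(b_i)$. These vectors form a basis
of $\K^k$, since the Moore matrix of a basis is invertible. For $\lambda\in\F_q$,
\[ \one+\lambda\beta_i=\iota(1+\lambda b_i), \]
and this lies in $\Gamma$ for at least $q-1\ge d+1$ values of $\lambda$. So
$\gamma$ is $d$-rich, and Theorem~\ref{thm:recon} gives a circuit for $P$ over
$\K$.

Represent $\K$ in an $\F$-basis whose first element is $1$. Each gate over $\K$ is
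simulated by $O(e^3)$ gates over $\F$, and the first coordinate of the output is
$P$.
\end{proof}

The proof of Theorem~\ref{thm:hitting} carries over, with a grid taken from a
small extension field. For example, an explicit univariate family over $\F_2$ of
degree $\Delta$ and complexity $\Delta^{\Omega(1)}$ gives polynomial-size hitting
sets for the multilinear members of $\cC(s)$. The earlier bound under this
assumption, due to Andrews~\cite{And20}, is slightly superpolynomial, though it
covers all of $\cC(s)$.

\subsection{Optimality among black-box constructions}

Finally we show that the exponent $O(k)$ is necessary for any proof that uses $C$
only by evaluating it. A {\em $C$-circuit} is a circuit which, besides additions
and multiplications, may contain gates that apply $C$ to $n$ inputs.

\begin{definition}[Black-box construction]
Let $\K$ be an infinite field. A black-box construction with parameters
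$(k,\Delta,n,D,S,h)$ assigns a set $\cH_P\subseteq\K^n$ of size at most $h$ to
each $P\in\K[x_1,\dots,x_k]$ with individual degrees less than $\Delta$. It must
have the following property: whenever a nonzero $C$ of total degree at most $D$
vanishes on $\cH_P$, some $C$-circuit with at most $S$ gates computes $P$.
\end{definition}

No explicitness is required of $\cH_P$, and the $C$-circuit may depend
arbitrarily on $P$ and $C$. By Remark~\ref{rem:blackbox}, our construction is of
this kind with $n=D=s$ and $S=s^{O(1)}$.

\begin{theorem}
\label{thm:lower}
Let $k\ge32$, $\Delta\ge2$ and $m=\lfloor k/32\rfloor\le n$. Every black-box
construction with $1\le S\le\Delta^{k/2}$ has
\[ h\ge\binom{D+m}{m}. \]
\end{theorem}
\begin{proof}
Suppose that $h$ is smaller. Then for every $P$ there is a nonzero $C$ of degree
at most $D$ that vanishes on $\cH_P$ and depends only on $Y_1,\dots,Y_m$. Take a
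$C$-circuit for $P$ with at most $S$ gates, and delete the inputs of $C$-gates
beyond the first $m$.

Let $d=k\Delta$, which exceeds the degree of $P$. Let $I$ be the ideal generated
by the monomials of degree $d+1$ in $x$. Consider a $C$-gate with inputs
$f_1,\dots,f_m\in\K[x]$, and let $T$ be the Taylor polynomial of $C$ of degree $d$
at the point $(f_1(0),\dots,f_m(0))$. Then
\[ C(f_1,\dots,f_m)\equiv T(f_1,\dots,f_m)\pmod I . \]
Replace every $C$-gate by a gate that applies its own polynomial $T$. By
induction over the gates, the output is unchanged modulo $I$.

Once the wiring is fixed, the coefficients of the output are polynomial functions
of the constants in the circuit and the coefficients of the polynomials $T$. There
are at most $2S\binom{m+d}{m}$ such parameters. The function $m\mapsto
(e(1+d/m))^m$ is increasing, so
\[ \binom{m+d}{m}\le\bigl(e(1+32\Delta)\bigr)^{k/32}
   \le(90\Delta)^{k/32}\le\Delta^{k/4}. \]
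The number of parameters is thus at most $2\Delta^{3k/4}$, which is less than
$\Delta^k$.

The polynomials $P$ form a space of dimension $\Delta^k$. For each wiring, those
that arise lie in the image of a polynomial map from a space of smaller
dimension, and hence in a hypersurface. There are finitely many wirings, and
finitely many hypersurfaces cannot cover a vector space over an infinite field.
This is a contradiction.
\end{proof}

For $n=D=s$ and $32\le k\le\sqrt s$, the theorem gives $h\ge s^{\Omega(k)}$. This
matches Theorem~\ref{thm:hitting} for all $\Delta\le s$. In particular, let $P$ be
multilinear, and let $k$ be a large enough multiple of $\log s$ that
$S=s^{O(1)}$ is at most $2^{k/2}$. Then $h\ge s^{\Omega(\log s)}$, however hard
$P$ is.

\section{Concluding Remarks}
\label{sec:concl}

Over $\CC$, we have determined the size of the hitting sets that black-box
constructions obtain from a hard polynomial, up to a constant factor in the
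exponent. Several questions remain.

The first concerns small characteristic. If $C$ is a $p$th power, the root in
(\ref{eq:root}) has multiplicity divisible by $p$, and a slide yields only a $p$th
power of the next entry. The exponent then grows with every slide. A single root
can be extracted efficiently when there are few variables~\cite{And20}, but we do
not know how to extract a long sequence of them. It is open whether hardness of a
univariate polynomial over $\F_2$ gives polynomial-size hitting sets for all of
$\cC(s)$.

Second, in characteristic zero Theorem~\ref{thm:main} assumes hardness over a
field that contains many roots of unity. Theorem~\ref{thm:axes} needs none, but it
is useful only for small $k$. It would be good to have the full trade-off from
hardness over $\mathbb Q$. Our reconstruction also has large depth, so it gives
nothing new for formulas or bounded-depth circuits.

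Finally, Theorem~\ref{thm:lower} leaves open whether an exponential lower bound
for an explicit multilinear polynomial implies deterministic polynomial-time
identity testing. It shows that a proof through hitting sets would have to use
either the circuit being tested or some special structure of the hard polynomial.

\end{document}
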